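\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\RP}{{\mathbb{RP}}^1}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Closed Geodesics of Equal Length as Incidences in $SL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The multiplicity of a length $\ell$ on a hyperbolic surface is the number of
closed geodesics of that length. For a closed surface the Selberg trace formula
bounds it by $O(e^{3\ell/4})$. We show that on every closed hyperbolic surface it is
at most $e^{20\ell/27}$ times a polynomial in $\ell$. More generally, we
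obtain the exponent $20\delta/27$ for every convex cocompact surface with critical
exponent $\delta$.

The proof does not use the trace formula. It treats an equality of traces as an
incidence between a point and a hyperplane section of $SL_2(\R)$, and it reduces the
problem to counting lenses formed by hyperbolas in the plane. As an application we
bound the number of conjugacy classes of a free group which have the same
$SL_2$-character.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the following question: how many closed geodesics on a
hyperbolic surface can have the same length?

Let $\Sigma$ be a closed orientable hyperbolic surface, and let $\mu(\ell)$ be the
number of oriented closed geodesics of length $\ell$ on $\Sigma$. Three facts about
this function are classical:
\begin{itemize}
\item It is unbounded on every $\Sigma$. Randol, \cite{Ra-2}, deduced this from trace
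identities of Horowitz, \cite{Ho}.
\item If $\Sigma$ is arithmetic, then $\mu(\ell)\gg e^{\ell/2}/\ell$ for arbitrarily
large values of $\ell$, see \cite{LS}.
\item On every $\Sigma$ one has $\mu(\ell)\ll e^{3\ell/4}/\ell$.
\end{itemize}
The last fact comes from the prime geodesic theorem of Selberg, Huber, and Randol,
\cite{Hu,Ra-1}, see also \cite{Bu}. By that theorem, the counting function of
primitive closed geodesics differs from a smooth function by $O(e^{3\ell/4}/\ell)$,
and so its jumps obey the same bound. The error term is conjectured to be
$O(e^{(1/2+\epsilon)\ell})$. It has been improved for certain arithmetic groups,
\cite{Iw,Ko}. For an arbitrary surface, as far as we know, the exponent $3/4$ has not
been lowered, either in the error term or in the bound for $\mu(\ell)$.

We lower it for $\mu(\ell)$. We prove that on every closed surface
$$\mu(\ell)\ll \ell^{\,O(1)}e^{20\ell/27},\qquad \frac{20}{27}=\frac34-\frac1{108},$$
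see Theorem \ref{main}. We do not reach the conjectural exponent $1/2$. Since our
argument relies on the lengths being exactly equal, it does not improve the error term
of the prime geodesic theorem either.

Our result and its proof touch on three other subjects.

{\bf Surfaces of infinite area.} The proof applies without change to any convex
cocompact surface and gives the exponent $20\delta/27$, where $\delta\in(0,1]$ is the
critical exponent. For these surfaces, the prime geodesic theorem of Naud, \cite{Na},
gives the exponent $\delta-\epsilon$ with some $\epsilon>0$ depending on the surface.
For $\delta>1/2$, that of Guillarmou and Naud, \cite{GN}, gives $\delta/2+1/4$, which
is larger than $20\delta/27$. Our saving is a fixed fraction of $\delta$, however small
$\delta$ is.

{\bf Incidence geometry.} The equation $\tr(wm)=T$ says that $w$ lies on a ``sphere''
of fixed radius centered at $m^{-1}$ in the three-dimensional quadric $SL_2(\R)$.
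Therefore our question is a relative of the unit distance problem in $\R^3$, and the
exponent $3/4$ corresponds to the bound $O(n^{3/2})$ of \cite{KMSS,Za-1}. Zahl,
\cite{Za-2}, improved that bound by cutting circles into arcs which meet pairwise at
most once. The idea of using such cuttings to pass this threshold is his. The cutting
method itself is due to Tamaki and Tokuyama, \cite{TT}, and it was developed in
\cite{AS,MT}. We use it in the form given by Sharir and Zahl, \cite{SZ}. Where the
Euclidean arguments partition space by polynomials, we factor elements of the
fundamental group.

{\bf Characters of free groups.} Non-conjugate elements of a free group may have the
same trace under all $SL_2$-representations, \cite{Ho}. Our theorem gives a bound on
the size of such a family which is valid for every element, see Corollary \ref{free}.
Other quantitative questions on these traces are studied in \cite{Ka}.

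The paper is organized in the following way. Section 2 collects the geometric facts
which we need. In Section 3 we define branching elements of a Fuchsian group and state
our main results, Theorems \ref{branch} and \ref{main}. They are proved in Sections 4
and 5. The last section contains the application to free groups.

\section{Background from hyperbolic geometry}

Let $\Hy$ be the upper half-plane with its hyperbolic distance $d$. Let
$\Gamma\subset SL_2(\R)$ be a non-elementary discrete subgroup containing $-Id$, and
let $\mathcal H\subset\Hy$ be the convex hull of its limit set. We assume throughout
that $\Gamma$ is {\it convex cocompact}, i.e.\ that $\Gamma\backslash\mathcal H$ is
compact. Elliptic elements are allowed. Such a group has no parabolic elements, so $Id$
is its only element of trace $2$. We denote the critical exponent of $\Gamma$ by
$\delta$. If $\Sigma=\Gamma\backslash\Hy$ is closed, then $\mathcal H=\Hy$ and
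$\delta=1$.

After a conjugation we may assume that $i\in\mathcal H$. We fix $D>0$ such that every
point of $\mathcal H$ lies within distance $D$ of the orbit $\Gamma i$. The constants
implied by $\ll$, $\gg$, $\asymp$, and $O(\cdot)$ may depend on $\Gamma$ and $D$.

The oriented closed geodesics of length $\ell$ on $\Sigma$, primitive or not,
correspond to the conjugacy classes in $\Gamma$ of trace $2\cosh(\ell/2)$. We denote
the number of these classes by $\mu(\ell)$.

Let $\|\cdot\|$ be the Euclidean norm of a vector or the operator norm of a matrix.
For $g\in SL_2(\R)$ and $X\geq1$ put
$$|g|=\|g\|^2=e^{d(i,gi)},\qquad B(X)=\{g\in\Gamma:\ |g|\leq X\}.$$
Note that $|g^{-1}|=|g|$. The following estimate is due to Sullivan, \cite{Su}. For a
closed surface it follows from a comparison of areas.

\begin{fact}\label{count}
$\#B(X)\ll X^{\delta}$ for $X\geq1$.
\end{fact}

\begin{lemma}\label{factor}\
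\begin{enumerate}
\item If $X,Y\geq1$, then every $g\in B(XY)$ is a product $g_1g_2$ with
$g_1\in B(e^DX)$ and $g_2\in B(e^DY)$.
\item Every conjugacy class in $\Gamma$ of trace $2\cosh(\ell/2)$, $\ell>0$, contains
an element $\gamma$ with $e^{\ell}\leq|\gamma|\leq e^{\ell+2D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The segment from $i$ to $gi$ lies in $\mathcal H$, and it contains a point $p$ with
$d(i,p)\leq\log X$ and $d(p,gi)\leq\log Y$. Choose $g_1\in\Gamma$ with
$d(g_1i,p)\leq D$, and put $g_2=g_1^{-1}g$.

(2) The axes of hyperbolic elements lie in $\mathcal H$. Hence some $\gamma$ in the
class has an axis passing within distance $D$ of $i$. Then
$\ell\leq d(i,\gamma i)\leq\ell+2D$.
\end{proof}

Every $g\in SL_2(\R)$ has a singular value decomposition
\begin{equation}\label{svd}
g=\|g\|\,e_g f_g^{\,t}+\|g\|^{-1}\,e_g^{\perp}(f_g^{\perp})^t,
\end{equation}
where $e_g,f_g$ are unit column vectors and $\perp$ is the rotation by $\pi/2$. We fix
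one such decomposition for each $g$, and we call $u(g)=\R e_g\in\RP$ the
{\it direction} of $g$. For any vector $v$, the component of $gv$ orthogonal to $u(g)$
has length at most $\|v\|/\|g\|$. If $|g|>1$, then $u(g^{-1})=\R f_g^{\perp}$. We
measure distances in $\RP$ by angles, and we write $|I|$ for the length of an interval
$I\subset\RP$.

\begin{lemma}\label{sector}
Fix $K\geq1$. For every $X\geq1$ and every interval $I\subset\RP$ of positive length,
$$\#\{g\in\Gamma:\ X/K\leq|g|\leq KX,\ u(g)\in I\}\ll_K(1+X|I|)^{\delta}.$$
\end{lemma}

\begin{proof}
Let $\alpha(Y)$ be the diagonal matrix with entries $Y^{1/2},Y^{-1/2}$, and let $k_g$
be the rotation with first column $e_g$. Then $gi=k_g\alpha(|g|)i$.

Fix an element $g_0$ of our set, and put $Y=\min(|g_0|,\max(1,|I|^{-1}))$. The point
$p=k_{g_0}\alpha(Y)i$ lies on the segment from $i$ to $g_0i$. Hence $d(hi,p)\leq D$ for
some $h\in\Gamma$.

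For any $g$ in the set, $k_{g_0}^{-1}k_g$ is, up to sign, a rotation by an angle at
most $|I|$. Therefore the squares of the four entries of
$\alpha(Y)^{-1}k_{g_0}^{-1}k_g\alpha(|g|)$ are at most
$$|g|/Y,\qquad 1,\qquad Y|g|\,|I|^2,\qquad Y/|g|.$$
By the choice of $Y$, each of these numbers is $O_K(1+X|I|)$. Thus
$e^{d(p,gi)}\ll_K1+X|I|$, and so $|h^{-1}g|\ll_K1+X|I|$. Now apply Fact \ref{count}.
\end{proof}

\section{Elements of equal trace}

From now on we fix a length $\ell\geq2$ and we write
$$x=e^{\ell},\qquad \lambda=x^{1/2},\qquad T=\lambda+\lambda^{-1}.$$
To each $m\in\Gamma$ we assign the surface
$$W_m=\{w\in SL_2(\R):\ \tr(wm)=T\}.$$
It is a hyperplane section of the quadric $SL_2(\R)$ in the four-dimensional space
$M_2(\R)$. A factorization $wm$ of an element of $\Gamma$ of trace $T$ is an incidence
between the point $w$ and the surface $W_m$. The following lemma restricts such
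incidences.

\begin{lemma}\label{lines}\
\begin{enumerate}
\item An affine line in $M_2(\R)$ contains at most two elements of $\Gamma$.
\item If $m_1,m_2,m_3\in\Gamma$ are distinct and
$W_{m_1}\cap W_{m_2}\cap W_{m_3}\neq\emptyset$, then $m_1,m_2,m_3$ are linearly
independent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For distinct $g,g'\in\Gamma$ we have
$$\det(g'-g)=2-\tr(g^{-1}g')\neq0.$$
Hence $\det(g+s(g'-g))-1$ is a polynomial of degree two in $s$, and its only roots are
$0$ and $1$.

(2) Suppose that $\sum c_jm_j=0$ with not all $c_j$ equal to zero. Multiply by a common
point $w$ of the three surfaces and take the trace. Since $T\neq0$, we get
$\sum c_j=0$. Thus $m_1,m_2,m_3$ lie on a line, contrary to (1).
\end{proof}

\begin{example}
Lemma \ref{lines} and the counting argument of K\H{o}v\'ari, S\'os, and Tur\'an,
\cite{KST}, already give the exponent $3\delta/4$. By Lemma \ref{factor}, each class of
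trace $T$ has a representative $wm$ with $|w|\ll x^{3/4}$ and $|m|\ll x^{1/4}$. Let
$k_w$ be the number of representatives with first factor $w$. By Lemma \ref{lines},
three distinct surfaces $W_m$ have at most two common points in $\Gamma$. Therefore
$$\mu(\ell)=\sum_wk_w\leq\sum_w\left(2+\binom{k_w}{3}\right)
\ll x^{3\delta/4}+(x^{\delta/4})^3\ll x^{3\delta/4}.$$
\end{example}

In order to do better we study pairs of elements of trace $T$ which differ only in a
short initial factor.

\begin{definition}
Let $G\geq1$. An element $z\in\Gamma$ is {\it $G$-branching} if $|z|\leq e^{3D}x/G$ and
there are distinct $g,g'\in B(e^DG)$ such that
$$\tr(gz)=\tr(g'z)=T.$$
We denote the set of $G$-branching elements by $Z(G)$.
\end{definition}

We can now state our main results.

\begin{theorem}\label{branch}
There is an absolute constant $c$ such that for all $\ell\geq2$ and all $G$ with
$1\leq G\leq x^{7/27}$,
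$$\#Z(G)\ll\ell^{\,c}\,x^{20\delta/27}.$$
\end{theorem}

\begin{theorem}\label{main}
Let $\Gamma$ be a non-elementary convex cocompact Fuchsian group with critical exponent
$\delta$. Then for all $\ell\geq2$,
$$\mu(\ell)\ll\ell^{\,c+1}e^{20\delta\ell/27}.$$
In particular, a closed orientable hyperbolic surface has
$O(\ell^{\,c+1}e^{20\ell/27})$ closed geodesics of length $\ell$. The implied constant
depends only on the surface.
\end{theorem}

The reason for the improvement is the following. If there were too many branching
elements, then many triples of surfaces $W_m$ would meet in two points of $\Gamma$ which
are very close to each other. On the first surface of such a triple, the other two cut
out curves which bound a small lens. But a family of conics cannot form too many
disjoint lenses.

\section{Proof of Theorem \ref{branch}}

By Fact \ref{count} we may assume that $\ell$ is larger than any given constant. Put
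$$M=x^{8/27},\qquad S=\left(\frac{x}{GM}\right)^{1/2}.$$
Since $1\leq G\leq x^{7/27}$, we have
\begin{equation}\label{sizes}
x^{6/27}\leq S\leq x,\quad S(GM)^{1/2}=\lambda,\quad GS^2=x^{19/27},\quad
G^2S\leq x^{20/27}.
\end{equation}

For each $z\in Z(G)$ we fix elements $g,g'$ as in the definition. We have
$|z|\leq e^{3D}S^2M$. Using Lemma \ref{factor}(1) twice, we also fix a factorization
$$z=bma,\qquad a,b\in B(e^DS),\quad m\in B(e^{5D}M).$$
We call $m$ the {\it core} of $z$, and we call the quadruple $(a,g,g',b)$ the
{\it frame} of $z$. Since the trace is invariant under cyclic permutations,
\begin{equation}\label{inc}
w=agb\quad\text{and}\quad w'=ag'b\quad\text{are two distinct points of }W_m.
\end{equation}
These two points depend only on the frame.

We have $\lambda<T\leq2\|a\|\,\|g\|\,\|b\|\,\|m\|$, and the same inequality holds with
$g'$ in place of $g$. By (\ref{sizes}), the product of our upper bounds for these four
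norms is $O(\lambda)$. Hence each bound is attained up to a constant factor:
\begin{equation}\label{tight}
|a|\asymp|b|\asymp S,\qquad |g|\asymp|g'|\asymp G,\qquad |m|\asymp M.
\end{equation}

Fact \ref{count} alone gives $O((GS)^{2\delta})$ possible frames. We first show that far
fewer occur.

\begin{lemma}\label{frames}
The elements of $Z(G)$ have $O(\ell\,x^{20\delta/27})$ distinct frames.
\end{lemma}

\begin{proof}
Consider an element with frame $(a,g,g',b)$ and core $m$. Let $y$ be any matrix with
$\|y\|\ll G^{1/2}$. Applying (\ref{svd}) to $a$ and $b$, and using (\ref{tight}), we get
$$ayb=\|a\|\,\|b\|\,(f_a^{\,t}ye_b)\,e_af_b^{\,t}+O(G^{1/2}).$$
Therefore
\begin{equation}\label{rankone}
\tr(aybm)=\|a\|\,\|b\|\,(f_a^{\,t}ye_b)\,(f_b^{\,t}me_a)+O(\lambda/S).
\end{equation}
For $y=g$ and for $y=g'$ the left side is $T>\lambda$. As $S$ is large, the main term is
then at least $\lambda/2$. The factors $\|a\|\,\|b\|$, $f_a^{\,t}ye_b$, and
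$f_b^{\,t}me_a$ are $O(S)$, $O(G^{1/2})$, and $O(M^{1/2})$, respectively. Since
$S(GM)^{1/2}=\lambda$, it follows that
\begin{equation}\label{large}
|f_b^{\,t}me_a|\gg M^{1/2},\qquad \|ge_b\|\gg G^{1/2},\qquad \|g'e_b\|\gg G^{1/2}.
\end{equation}
For $y=g-g'$ the left side of (\ref{rankone}) vanishes. Together with (\ref{large}) this
gives
\begin{equation}\label{small}
|f_a^{\,t}v|\ll G^{1/2}/S,\qquad\text{where }v=(g-g')e_b.
\end{equation}

There are $O((SG)^{\delta})$ choices of $b$ and $g$. We fix them and count the pairs
$(g',a)$ which complete them to a frame. Let $\theta$ be the smallest number of the form
$2^k/S$, with $k$ a non-negative integer, for which $\|v\|\leq\theta G^{1/2}$. Then
$1/S\leq\theta\ll1$, so $\theta$ takes $O(\ell)$ values. We fix $\theta$ as well.

By (\ref{large}), the angle between $ge_b$ and $g'e_b$ is $O(\theta)$. The component of
$g'e_b$ orthogonal to $u(g')$ has length $O(G^{-1/2})$, so the angle between $g'e_b$ and
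$u(g')$ is $O(1/G)$. Thus $u(g')$ lies in a fixed interval of length $O(\theta+1/G)$. By
Lemma \ref{sector} there are $O((1+\theta G)^{\delta})$ choices of $g'$.

Given $g'$, there are $O(\theta^{-\delta})$ choices of $a$. For $\theta=1/S$ this is
Fact \ref{count}. For $\theta>1/S$ we have $\|v\|>\theta G^{1/2}/2$. Then (\ref{small})
shows that $u(a^{-1})=\R f_a^{\perp}$ makes an angle $O(1/(\theta S))$ with $v$, and
Lemma \ref{sector} applies to $a^{-1}$.

Hence, for each $\theta$, the number of pairs $(g',a)$ is
$$O\big((\theta^{-1}+G)^{\delta}\big)=O\big((S+G)^{\delta}\big).$$
The total number of frames is therefore $O(\ell\,(GS^2+G^2S)^{\delta})$, and
(\ref{sizes}) completes the proof.
\end{proof}

Next we introduce coordinates on $W_m$. If $w\in W_m$, then both $wm$ and $mw$ have
eigenvalues $\lambda$ and $\lambda^{-1}$. We put
$$P_m(w)=(\xi,\eta)\in\RP\times\RP,$$
where $\xi$ is the $\lambda$-eigenline of $wm$ and $\eta$ is the
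$\lambda^{-1}$-eigenline of $mw$. The $\lambda^{-1}$-eigenline of $wm$ is then
$m^{-1}\eta$. Hence $P_m(w)$ determines $wm$, and $P_m$ is injective.

For distinct $m,m'\in B(e^{5D}M)$ we define a matrix
$$F_{m,m'}=m'-\kappa m,\qquad\text{where}\quad
\kappa=\frac{T-\lambda^{-1}\tau}{\lambda-\lambda^{-1}},\quad \tau=\tr(m^{-1}m').$$

\begin{lemma}\label{mobius}
Let $m,m',m''$ be distinct elements of $B(e^{5D}M)$.
\begin{enumerate}
\item The matrix $F_{m,m'}$ is invertible, and so it defines a M\"obius transformation
of $\RP$.
\item If $w\in W_m\cap W_{m'}$, then $P_m(w)$ lies on the graph of this transformation.
\item If $W_m\cap W_{m'}\cap W_{m''}\neq\emptyset$, then $F_{m,m'}$ and $F_{m,m''}$
define different transformations.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $h=m^{-1}m'$. Substituting $\kappa=(\lambda^2+1-\tau)/(\lambda^2-1)$ we get
$$\det F_{m,m'}=\det(h-\kappa Id)=\kappa^2-\tau\kappa+1
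=\frac{(\tau-2)(\tau-T^2+2)}{T^2-4}.$$
Here $\tau\neq2$, because $h\neq Id$. Moreover $\tau\neq T^2-2$ for large $\ell$,
because $|\tau|\ll M$ and $T^2-2>x$.

(2) Let $v_+,v_-$ be eigenvectors of $wm$ for $\lambda,\lambda^{-1}$. Write
$hv_+=sv_++s'v_-$. In the basis $v_+,v_-$ the diagonal entries of $h$ are $s$ and
$\tau-s$. Therefore
$$T=\tr(wm')=\tr(wm\cdot h)=\lambda s+\lambda^{-1}(\tau-s),$$
which means that $s=\kappa$. Thus $F_{m,m'}v_+=s'mv_-$, and this vector is non-zero by
(1). It remains to note that $P_m(w)=(\R v_+,\R mv_-)$.

(3) If the two matrices were proportional, then $m,m',m''$ would be linearly dependent.
This is excluded by Lemma \ref{lines}(2).
\end{proof}

In these coordinates the two points (\ref{inc}) are close to each other.

\begin{lemma}\label{near}
There is a constant $K_1$, depending only on $\Gamma$ and $D$, with the following
property. Let $I(h)\subset\RP$ be the closed interval of radius $K_1/S$ centered at
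$u(h)$. If $z\in Z(G)$ has frame $(a,g,g',b)$ and core $m$, then $P_m(agb)$ and
$P_m(ag'b)$ both lie in the rectangle
$$R_z=I(a)\times I(b^{-1}).$$
\end{lemma}

\begin{proof}
Let $P_m(agb)=(\xi,\eta)$, and let $v$ be a unit vector in $\xi$. Then
$\lambda v=a(gbmv)$. The component of this vector orthogonal to $u(a)$ has length at
most
$$\|a\|^{-1}\|g\|\,\|b\|\,\|m\|\ll(GM)^{1/2}=\lambda/S.$$
Hence $\xi$ makes an angle $O(1/S)$ with $u(a)$. The line $\eta$ is the
$\lambda$-eigenline of $(magb)^{-1}=b^{-1}(g^{-1}a^{-1}m^{-1})$. By the same estimate it
makes an angle $O(1/S)$ with $u(b^{-1})$. The argument for $g'$ is identical.
\end{proof}

We need the following theorem of Sharir and Zahl (Theorem 1.1 of \cite{SZ}), which we
state only for curves of degree at most two. To {\it cut} a curve means to remove
finitely many points from it and to pass to the connected components of what remains.

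\begin{theorem}\label{cut}
There are absolute constants $K_0$ and $c\geq1$ such that any $k\geq1$ algebraic curves
in $\R^2$ of degree at most two, no two of which have a common component, can be cut
into at most $K_0k^{3/2}(\log2k)^c$ Jordan arcs, any two of which have at most one
common point.
\end{theorem}

\begin{corollary}\label{lens}
Consider the graphs in $\R^2$ of $k\geq1$ distinct real M\"obius transformations. Let
$R_1,\dots,R_n$ be pairwise disjoint closed rectangles with sides parallel to the axes.
Suppose that for each $j$ two of the graphs have two common points in $R_j$. Then
$n\ll k^{3/2}(\log2k)^c$.
\end{corollary}

\begin{proof}
Each graph is either a line or a hyperbola $(s-s_0)(t-t_0)=q$ with $q\neq0$. In
particular, the graphs are distinct irreducible curves. Cut them as in Theorem
\ref{cut}. Every branch of a graph is homeomorphic to $\R$, so the number of removed
points is less than the number of arcs. Let $E$ consist of all the removed points and
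of the centers $(s_0,t_0)$ of all the hyperbolas. Then $\#E\ll k^{3/2}(\log2k)^c$, and
it is enough to show that every $R_j$ meets $E$.

Suppose that $R_j\cap E=\emptyset$, and let $P,P'\in R_j$ be distinct common points of
two graphs. If $P$ and $P'$ were on different branches of a hyperbola, then its center
would lie in $R_j$. Hence they lie on one branch of each of the two graphs. A branch is
the graph of a monotone function, so its part between $P$ and $P'$ is contained in
$R_j$. This part contains no removed point, and therefore it lies in a single arc. We
have found two arcs, on different curves, which both contain $P$ and $P'$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{branch}]
We call $z\in Z(G)$ {\it popular} if at least two other elements of $Z(G)$ have the same
frame as $z$. By Lemma \ref{frames}, only $O(\ell\,x^{20\delta/27})$ elements are not
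popular.

We split the popular elements into a bounded number of classes. By (\ref{tight}) and
Lemma \ref{sector}, each of the intervals $I(a)$ which occur meets $I(a')$ for only
$O(1)$ of the elements $a'$ which occur. Hence the elements $a$ can be colored with
$O(1)$ colors so that distinct elements of the same color have disjoint intervals. We
color the elements $b$ in the same way, using the intervals $I(b^{-1})$. We also fix
three equally spaced points of $\RP$. Since $S$ is large, for each $z$ one of these
points lies in neither $I(a)$ nor $I(b^{-1})$. We classify the popular elements by the
color of $a$, the color of $b$, and a choice of such a point.

Let $Z'$ be one of the classes. Send its chosen point to infinity by a projective
change of coordinate on $\RP$. Then each $R_z$, for $z\in Z'$, is a closed rectangle in
$\R^2$ with sides parallel to the axes.

Fix $m\in B(e^{5D}M)$, and let $Z'_m$ be the set of elements of $Z'$ with core $m$.
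Since $z=bma$, distinct elements of $Z'_m$ differ in $a$ or in $b$. Therefore the
rectangles $R_z$, for $z\in Z'_m$, are pairwise disjoint. Let $\mathcal F_m$ be the set
of M\"obius transformations defined by the matrices $F_{m,m'}$, where
$m'\in B(e^{5D}M)$ and $m'\neq m$. It has $O(M^{\delta})$ elements.

Let $z\in Z'_m$. As $z$ is popular, two other elements of $Z(G)$ have its frame
$(a,g,g',b)$. Let $m'$ and $m''$ be their cores. Since the frame and the core determine
an element, $m,m',m''$ are distinct. By (\ref{inc}), both $w=agb$ and $w'=ag'b$ lie in
$W_m\cap W_{m'}\cap W_{m''}$. The points $P_m(w)$ and $P_m(w')$ are distinct, and by
Lemma \ref{near} they lie in $R_z$. By Lemma \ref{mobius} they are common points of the
graphs of two different members of $\mathcal F_m$.

Corollary \ref{lens} now gives $\#Z'_m\ll\ell^{\,c}M^{3\delta/2}$. Summing over the
$O(M^{\delta})$ possible cores and over the $O(1)$ classes, we see that the number of
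popular elements is
$$O(\ell^{\,c}M^{5\delta/2})=O(\ell^{\,c}x^{20\delta/27}).$$
\end{proof}

\section{Proof of Theorem \ref{main}}

Using Lemma \ref{factor}(2), we choose a set $\mathcal C$ of representatives of the
conjugacy classes of trace $T$ such that $x\leq|\gamma|\leq e^{2D}x$ for all
$\gamma\in\mathcal C$. Thus $\#\mathcal C=\mu(\ell)$. We shall remove longer and longer
initial factors from the elements of $\mathcal C$, and record a step at which an element
ceases to be distinguishable from the others.

Let $J$ be the largest integer with $2^J\leq x^{7/27}$. For $\gamma\in\mathcal C$ and
$0\leq j\leq J$, let $p_j$ be the point of the segment from $i$ to $\gamma i$ at
distance $j\log2$ from $i$. Choose $g_j(\gamma)\in\Gamma$ with
$d(g_j(\gamma)i,p_j)\leq D$, and put $z_j(\gamma)=g_j(\gamma)^{-1}\gamma$. Then
\begin{equation}\label{tails}
\gamma=g_j(\gamma)z_j(\gamma),\qquad |g_j(\gamma)|\leq e^D2^j,\qquad
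|z_j(\gamma)|\leq e^{3D}x/2^j.
\end{equation}
We also put $g_{-1}(\gamma)=Id$ and $z_{-1}(\gamma)=\gamma$. Since $p_0=i$ and
consecutive points $p_j$ are at distance $\log2$,
\begin{equation}\label{step}
z_{j-1}(\gamma)z_j(\gamma)^{-1}=g_{j-1}(\gamma)^{-1}g_j(\gamma)\in B(2e^{2D})
\qquad\text{for }0\leq j\leq J.
\end{equation}

We say that $\gamma$ is {\it isolated at step $j$} if $z_j(\gamma)\neq z_j(\gamma')$ for
all other $\gamma'\in\mathcal C$. Every element is isolated at step $-1$. For
$0\leq j\leq J$, let $\mathcal C_j$ be the set of elements which are isolated at step
$j-1$ but not at step $j$.

\begin{lemma}\label{merge}
$\#\mathcal C_j\ll\#Z(2^j)$.
\end{lemma}

\begin{proof}
Let $\gamma\in\mathcal C_j$ and $z=z_j(\gamma)$. There is $\gamma'\neq\gamma$ in
$\mathcal C$ with $z_j(\gamma')=z$. Then $g_j(\gamma)\neq g_j(\gamma')$, and
(\ref{tails}) shows that $z$ is $2^j$-branching. By (\ref{step}), there are $O(1)$
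possibilities for $z_{j-1}(\gamma)$ once $z$ is known. Finally, $z_{j-1}(\gamma)$
determines $\gamma$, because $\gamma$ is isolated at step $j-1$.
\end{proof}

Every element of $\mathcal C$ either is isolated at step $J$ or belongs to one of the
sets $\mathcal C_0,\dots,\mathcal C_J$. By (\ref{tails}) and Fact \ref{count}, the
number of elements isolated at step $J$ is
$O((x/2^J)^{\delta})=O(x^{20\delta/27})$. Since $J\ll\ell$, Lemma \ref{merge} and
Theorem \ref{branch} give
$$\mu(\ell)\ll x^{20\delta/27}+\sum_{j=0}^{J}\#Z(2^j)\ll\ell^{\,c+1}x^{20\delta/27}.$$
Theorem \ref{main} is proved. \qed

\section{$SL_2$-characters of free groups}

Let $F_r$ be the free group of rank $r\geq2$. Two of its elements are called
{\it trace equivalent} if they have the same trace under every representation
$F_r\to SL_2(\C)$. For example, every word in two generators is trace equivalent to the
same word read backwards. Horowitz, \cite{Ho}, showed that a trace equivalence class can
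contain arbitrarily many conjugacy classes. Theorem \ref{main} limits how quickly their
number can grow. For comparison, $F_r$ has about $(2r-1)^n/n$ conjugacy classes of
length $n$.

\begin{corollary}\label{free}
For every $\epsilon>0$ and every $v\in F_r$ of length $n$, the elements trace equivalent
to $v$ form
$$O_{r,\epsilon}\big((2r-1)^{(20/27+\epsilon)n}\big)$$
conjugacy classes.
\end{corollary}

\begin{proof}
Take $r$ geodesics through $i$ such that consecutive ones meet at the angle $\pi/r$. Let
$\rho:F_r\to SL_2(\R)$ send the generators to translations by a distance $L$ along these
geodesics. A reduced word $y$ of length $k$ determines a broken geodesic from $i$ to
$\rho(y)i$. It has $k$ segments of length $L$, and all its angles are at least $\pi/r$.
By the standard estimate for broken geodesics in $\Hy$, there is a constant $K$,
depending only on $r$, such that for all sufficiently large $L$,
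\begin{equation}\label{broken}
k(L-K)\leq d(i,\rho(y)i)\leq kL.
\end{equation}
It follows that $\Gamma=\pm\rho(F_r)$ is a convex cocompact group isomorphic to
$F_r\times\{\pm Id\}$, and that its critical exponent satisfies
$$\delta\leq\frac{\log(2r-1)}{L-K}.$$

Every non-trivial element of $F_r$ has a hyperbolic image. Hence the identity is trace
equivalent only to itself, and we may assume that $v\neq1$. Applying (\ref{broken}) to
the powers of a cyclically reduced conjugate of $v$, we see that the translation length
$\ell$ of $\rho(v)$ satisfies $L-K\leq\ell\leq nL$. Distinct conjugacy classes of
elements trace equivalent to $v$ give, after multiplication by a common sign, distinct
conjugacy classes in $\Gamma$ of trace $2\cosh(\ell/2)$. By Theorem \ref{main}, their
number is
$$O_{r,L}\Big(n^{c+1}(2r-1)^{\frac{20}{27}\cdot\frac{L}{L-K}\,n}\Big).$$
It remains to choose $L$ large enough in terms of $r$ and $\epsilon$.
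\end{proof}

We have no reason to think that the exponent in Corollary \ref{free} is sharp, since the
proof uses only one representation of $F_r$. For closed surfaces, the arithmetic
examples and Theorem \ref{main} place the best exponent valid for all surfaces between
$1/2$ and $20/27$. Its determination remains open. We also leave aside surfaces with
cusps, for which Lemmas \ref{factor} and \ref{lines} fail as stated.

\end{document}
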